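# Which sets are sets of critical values? An exact form of the Morse–Sard theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ and $s>1$ we characterize the compact sets that occur as the set of critical values of a $C^s$ function of $n$ variables. The criterion is the finiteness of a nested fractional variation. In contrast with the case $n=1$, it cannot in general be expressed through gap lengths or the growth of covering numbers. We also find the exact Hausdorff gauge in the Morse–Sard–Federer theorem, for every rank. In particular, the classical Sard theorem improves by a sharp power of a logarithm.

## 1. Introduction

Throughout, $s=k+\alpha$, where $k\ge1$ is an integer and $0<\alpha\le1$. The class $C^{k,\alpha}$ consists of the $C^k$ maps whose $k$-th derivative is locally $\alpha$-Hölder. For integer $s$, the symbol $C^s$ has its usual meaning. Otherwise $C^s=C^{k,\alpha}$. Thus $C^s\subset C^{k,\alpha}$ in all cases.

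For a map $f$ from an $n$-manifold to $\mathbb R^m$, and $0\le q<\min(n,m)$, put
$$\mathrm{CV}_q(f)=f(\{x:\operatorname{rank}Df(x)\le q\}).$$
When $m=1$, the set $\mathrm{CV}_0(f)$ is the set of all critical values. The converse Morse–Sard problem asks which sets arise in this way.

### Previous results

Let $f\in C^{k,\alpha}$ and $d=q+(n-q)/s$.

* **Measure.** One has $\mathcal H^d(\mathrm{CV}_q(f))=0$. This is due, in increasing generality, to Morse [13], Sard [14], Dubovitskiĭ and Federer [6, 3.4.3], Bates [2] and Moreira [12]. Ferone, Korobkov and Roviello [7] extend it to Sobolev classes and to statements about fibres.
* **Entropy.** Yomdin [17, 18] proved that, for a compact domain, $\mathrm{CV}_q(f)$ can be covered by $O(\varepsilon^{-d})$ balls of radius $\varepsilon$. Conversely, a compact set of upper box dimension strictly less than $n/s$ is contained in some $\mathrm{CV}_0(f)$. See also [1, 8].
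* **One variable.** For $n=m=1$ the problem is solved. A compact set lies in the set of critical values of a $C^s$ function on a compact interval if and only if it is null and its gaps $G$ satisfy $\sum|G|^{1/s}<\infty$. See Bates and Norton [3], and the earlier work of Kaufman [9] and of Laczkovich and Preiss [10].

For $n\ge2$ these results leave open the sets of critical dimension $n/s$. They suggest that the criterion should be $\sum|G|^{n/s}<\infty$. We show that this is false, and we find the correct criterion.

### New results

We use the maximum norm on $\mathbb R^m$, and $B(y,t)$ denotes a closed ball. Let $Y\subset\mathbb R^m$ be nonempty and compact. Let $T(Y)$ be the family of half-open dyadic cubes $I$ that meet $Y$ and have side $\ell(I)=2^{-j(I)}\le1$. We call $j(I)$ the generation of $I$, and write $N_j(Y)$ for the number of cubes of generation $j$ meeting $Y$.

For an integer $p\ge1$ and $d>0$, define
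$$V_{p,d}(Y)=\sup_\nu\sum_{I\in T(Y)}\ell(I)^{d/p}\,\nu(I)^{1-1/p}.$$
The supremum is over Borel probability measures on $Y$, and $0^0=0$. Lemma 1 below computes this quantity by an explicit recursion.

**Theorem A.** *Let $M$ be a closed smooth manifold of dimension $n\ge2$, and let $Y\subset\mathbb R^m$ be nonempty and compact. The following are equivalent.*

1. *$Y=\mathrm{CV}_0(f)$ for some $f\in C^s(M,\mathbb R^m)$.*
2. *$Y\subset\mathrm{CV}_0(f)$ for some $f\in C^{k,\alpha}(M,\mathbb R^m)$.*
3. *$V_{n,n/s}(Y)<\infty$.*
4. *Some probability measure $\mu$ on $Y$ satisfies*
$$\sup_{y\in Y}\int_0^1\frac{dr}{\mu(B(y,r^s))^{1/n}}<\infty .$$

A *gauge* is a continuous nondecreasing function $h:[0,1]\to[0,\infty)$ that vanishes exactly at $0$.

**Theorem B.** *Let $0\le q<\min(n,m)$ and $d=q+(n-q)/s$. For a gauge $h$, put*
$$\mathcal J(h)=\int_0^1\Big(\frac{t^d}{h(t)}\Big)^{1/(n-q)}\frac{dt}t .$$

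(a) *If $\mathcal J(h)=\infty$, then $\mathcal H^h(\mathrm{CV}_q(f))=0$ for every $f\in C^{k,\alpha}(\mathbb R^n,\mathbb R^m)$.*

(b) *Suppose that $\mathcal J(h)<\infty$, that $h(t)/t^q$ is nondecreasing, and that $h(t)/t^m$ is nonincreasing. Then $\mathcal H^h(\mathrm{CV}_q(f))>0$ for some $f\in C^s(\mathbb R^n,\mathbb R^m)$.*

Consider Sard's original setting, where $n>m$ and $f\in C^{n-m+1}(\mathbb R^n,\mathbb R^m)$. By Theorem B, the critical values are null for a gauge that equals
$$t^m\big(\log(1/t)\big)^{n-m+1}$$
near $0$. The exponent of the logarithm cannot be increased.

**Theorem C.** *Let $s>n\ge2$ and let $M$ be a closed $n$-manifold. There are compact null sets $Y,Y'\subset[0,1]$ with the same gap lengths, counted with multiplicity, such that:*

* *the gaps satisfy $\sum|G|^{n/s}<\infty$;*
* *$Y'$ is the set of critical values of a $C^s$ function on $M$;*
* *$Y$ is not contained in the set of critical values of any $C^{k,\alpha}$ function on $M$.*

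The $\varepsilon$-neighbourhoods of $Y$ and $Y'$ have the same measure, so their covering numbers are comparable at every scale. Hence neither gap lengths nor the order of growth of covering numbers can decide the problem.

To my knowledge, all three theorems are new for $n\ge2$. Theorem A settles the converse problem for real-valued functions, and for rank zero in any target dimension. For positive rank we determine the gauge but do not characterize the sets.

### Method and credit

The starting point is Duda's work on smoothing a function of one variable by a change of variable [5], which builds on Laczkovich–Preiss [10] and Lebedev [11]. Duda nests one fractional variation inside another. He proves finiteness using Rolle's theorem and Hölder's inequality. For the converse, he uses the variation to allot *length* in a new domain, and glues in rescaled smooth steps. Slowly growing multipliers turn his $O$-estimates into $o$-estimates.

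We nest the variation through all dyadic scales and use it to allot *volume*. This requires two further ingredients. The first is a way to pack boxes with margins without accumulating losses (Section 3). The second is a use of the isoperimetric inequality to show that the cost of the margins is unavoidable (Section 4).

Constructions with nested boxes go back to Whitney [16]. Condition 4 of Theorem A is a majorizing measure condition in the sense of Fernique and Talagrand (see [15]), and the equivalence of 3 and 4 is modelled on that theory.

Besides textbook results, we use the following theorem of Yomdin [17]. It is the scalar polynomial case of [18, Theorem 9.2].

**Yomdin's lemma.** *Let $P$ be a real polynomial of degree at most $k$ on $\mathbb R^p$, and let $t,\varepsilon>0$. The image under $P$ of $\{x:|x-x_0|\le t,\ |\nabla P(x)|\le\varepsilon\}$ can be covered by $C(p,k)$ intervals of length $\varepsilon t$.*

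## 2. The nested variation

Fix $Y$ and $p$, and put $T=T(Y)$ and $\theta=1-1/p$. All cubes in this section belong to $T$. We write $J\prec I$ if $J$ is a child of $I$. For positive coefficients $a=(a_I)$, let
$$V(a)=\sup_\nu\sum_{I}a_I\,\nu(I)^\theta .$$
Define $S_N(I)=0$ if $j(I)>N$. For $j(I)\le N$, define
$$S_N(I)=a_I+\Big(\sum_{J\prec I}S_N(J)^p\Big)^{1/p},\qquad\text{and put}\qquad V_N=\Big(\sum_{j(I)=0}S_N(I)^p\Big)^{1/p}.$$

**Lemma 1.** *The numbers $V_N$ increase to $V(a)$. Moreover, there are probability measures $\nu_N$ on $Y$ such that*
$$\sum_{I\ni y,\ j(I)\le N}a_I\,\nu_N(I)^{-1/p}=V_N\qquad\text{for all }y\in Y.\tag{2.1}$$

*Proof.* Hölder's inequality and induction, starting at generation $N$, give
$$\sum_{J\subset I,\ j(J)\le N}a_J\nu(J)^\theta\le S_N(I)\nu(I)^\theta .$$
One more application gives $\sum_{j(I)\le N}a_I\nu(I)^\theta\le V_N$.

To define $\nu_N$, divide unit mass among the cubes of generation $0$ in proportion to $S_N^p$. Divide the mass of each cube among its children in the same way, down to generation $N$. Place the mass of each final cube $I$ at a point of $Y\cap I$.

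Then $S_N(I)\nu_N(I)^{-1/p}=V_N$ when $j(I)=0$. For $J\prec I$ with $j(J)\le N$, we have
$$S_N(J)\nu_N(J)^{-1/p}=(S_N(I)-a_I)\,\nu_N(I)^{-1/p}.$$
Telescoping gives (2.1). Integrating (2.1) against $\nu_N$ shows that the upper bound $V_N$ is attained. Now let $N\to\infty$. ∎

For summable weights $w_I\ge0$, write $W(I)=\sum_{J\subset I}w_J$.

**Lemma 2.**

(a) *Let $w$ be summable. Suppose that $w_I>0$ and $a_IW(I)^\theta\le Cw_I$ for every $I$ in a family $\mathcal F\subset T$. Then every probability measure $\nu$ on $Y$ satisfies*
$$\sum_{I\in\mathcal F}a_I\nu(I)^\theta\le pC\Big(\sum_{I\in T}w_I\Big)^{1/p}.$$

(b) *If $V(a)<\infty$, there are positive weights with $\sum w_I\le V(a)^p$ and $a_IW(I)^\theta\le w_I$ for all $I$.*

*Proof.* (a) Put $H(I)=W(I)^{1/p}\nu(I)^\theta$. By Hölder's inequality,
$$\sum_{J\prec I}H(J)\le (W(I)-w_I)^{1/p}\nu(I)^\theta\le H(I).$$
For $I\in\mathcal F$, concavity gives
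$$W(I)^{1/p}-(W(I)-w_I)^{1/p}\ge\frac{w_I}{pW(I)^\theta}\ge\frac{a_I}{pC}.$$
Thus $H(I)-\sum_{J\prec I}H(J)$ is always nonnegative, and is at least $a_I\nu(I)^\theta/(pC)$ for $I\in\mathcal F$. The sum of these differences is at most $\sum_{j(I)=0}H(I)\le(\sum w_I)^{1/p}$.

(b) Put $S=\lim S_N$, which satisfies the same recursion. Define
$$w_I=S(I)^p-\sum_{J\prec I}S(J)^p=S(I)^p-(S(I)-a_I)^p\ge a_IS(I)^{p-1}.$$
Telescoping gives $W(I)\le S(I)^p$, and both assertions follow. ∎

The weights in (b) satisfy $w_I\ge a_I^p$. Together with Hölder's inequality in each generation, this gives
$$\Big(\sum_jN_j(Y)2^{-jd}\Big)^{1/p}\le V_{p,d}(Y)\le\sum_j\big(N_j(Y)2^{-jd}\big)^{1/p}.\tag{2.2}$$
Also, $V_{p,d}$ is monotone in $Y$. It is finitely subadditive because $t\mapsto t^\theta$ is subadditive.

**Lemma 3.** *If $V(a)<\infty$, there are numbers $1\le\lambda_j\to\infty$ such that the coefficients $\lambda_{j(I)}a_I$ also have finite variation.*

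*Proof.* Let $\varepsilon_N=\sup_\nu\sum_{j(I)\ge N}a_I\nu(I)^\theta$, a nonincreasing sequence. Suppose that $\varepsilon_N>c>0$ for all $N$.

For any $L$, we can then choose measures $\nu^1,\dots,\nu^L$ and disjoint finite blocks of generations such that $\nu^i$ contributes more than $c$ on the $i$-th block. The average of these measures dominates each $\nu^i/L$. Hence $V(a)\ge cL^{1-\theta}=cL^{1/p}$, which is impossible for large $L$.

Thus $\varepsilon_N\to0$. Choose $j_1<j_2<\cdots$ with $\varepsilon_{j_i}\le2^{-i}$, and put $\lambda_j=1+\#\{i:j_i\le j\}$. ∎

**Lemma 4.** *Conditions 3 and 4 of Theorem A are equivalent.*

*Proof.* Here $p=n\ge2$ and $a_I=\ell(I)^{1/s}$. The integral in condition 4 is comparable to
$$\Pi_\mu(y)=\sum_{j\ge0}2^{-j/s}\mu(B(y,2^{-j}))^{-1/n}.$$

Assume condition 3, and let $\mu$ be the weak limit of a subsequence of $(\nu_N)$. Along this subsequence, $\mu(B)\ge\limsup\nu_N(B)$ for closed balls $B$. The cube of generation $j$ containing $y$ lies in $B(y,2^{-j})$. So (2.1) bounds every partial sum of $\Pi_\mu(y)$ by $V(a)$.

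Conversely, assume condition 4. Given $\nu$, put $\sigma=\mu+\nu$. Let $I^*$ be the union of $I$ and its $3^m-1$ dyadic neighbours. Summing over the cubes of generation $j$ with $\sigma(I)>0$, define
$$\Sigma_j=\sum\sigma(I)^\theta,\qquad \Sigma_j'=\sum\sigma(I)\,\sigma(I^*)^{-1/n}.$$
Hölder's inequality and subadditivity give
$$\Sigma_j\le(\Sigma_j')^\theta\Big(\sum\sigma(I^*)^\theta\Big)^{1/n}\le(\Sigma_j')^\theta(3^m\Sigma_j)^{1/n}.$$
Hence $\Sigma_j\lesssim\Sigma_j'$. Since $B(y,2^{-j})\subset I^*$ for $y\in I$, we obtain
$$\sum_Ia_I\nu(I)^\theta\lesssim\sum_j2^{-j/s}\Sigma_j'\le\int\Pi_\mu\,d\sigma\le2\sup_Y\Pi_\mu .\qquad∎$$

## 3. Constructing a map from the variation

**Proposition 5.** *Let $n\ge1$ and $V_{n,n/s}(Y)<\infty$. There is $f\in C^s(\mathbb R^n,\mathbb R^m)$, constant outside a compact set, with $\mathrm{CV}_0(f)=Y$.*

*Proof.* Integer translations and dyadic dilations preserve finiteness of the variation. We may therefore assume $Y\subset[0,1)^m$, so that $T=T(Y)$ has one root.

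Put $\theta=1-1/n$. Lemmas 3 and 2(b) provide numbers $1\le\lambda_j\to\infty$ and summable positive weights such that
$$a_I:=\lambda_{j(I)}\ell(I)^{1/s}\quad\text{satisfies}\quad a_IW(I)^\theta\le w_I .\tag{3.1}$$

We shall construct a finitely branching rooted tree. Each vertex $A$ will carry a nondegenerate closed axis-parallel box $R_A\subset\mathbb R^n$ and a point $y_A\in Y$. Each non-root vertex $A$, with parent $A^-$, will also carry a cube $I_A\in T$. For a fixed $c>0$, let $R_A^+$ be the open box obtained by enlarging $R_A$ by $c\,a_{I_A}$ on every side. We require:

* **(P1)** $R_A^+\subset R_{A^-}$, and siblings have disjoint boxes $R_A^+$.
* **(P2)** $|y_A-y_{A^-}|\le2\ell(I_A)$.
* **(P3)** The maximum of $\ell(I_A)$ over vertices of depth $t$ decays exponentially in $t$.
* **(P4)** The points $y_A$ are dense in $Y$.

For $n=1$, use the tree $T$ itself, with $I_A=A$, $y_A\in Y\cap A$ and $c=1$. Give $R_I$ the length $2\sum_{J\subsetneq I}a_J$, which is finite by (3.1). The enlarged intervals of the children of $I$ then fit side by side in $R_I$.

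Steps 1–3 give the construction for $n\ge2$.

**Step 1: a balanced tree.** Let $\hat I$ be the parent of $I$, with $\hat I=I$ for the root. Put
$$b_I=w_{\hat I},\qquad \tau_I=2^{-m-1}a_{\hat I},\qquad b(A)=\sum_{I\in A}b_I\quad(A\subset T).$$
Then $b(T)<\infty$. Identify cubes with finite words and order them lexicographically, so that a cube precedes its descendants.

Let $A$ be a nonempty order-convex subset of $T$, and let $e=e(A)$ be a largest cube in $A$. We claim that every member of $A$ is contained in $\hat e$. Let $Q$ be the smallest dyadic cube containing all members of $A$. If $Q\in A$, then $e=Q$. Otherwise $A$ meets the subtrees of two different children of $Q$. By convexity it contains the later of these two children, so $\hat e=Q$. This proves the claim.

Moreover, $\hat e\notin A$ unless $e$ is the root. It follows that $b(A)\le2^{m+1}W(\hat e)$. By (3.1),
$$\tau_e\,b(A)^\theta\le b_e,\qquad\text{and hence}\qquad \tau_e\le b(A)^{1/n}.\tag{3.2}$$

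Split $A$ at its median by putting
$$A_1=\{I\in A:b(\{J\in A:J\le I\})\le b(A)/2\},$$
$$A_2=\{I\in A:b(\{J\in A:J\ge I\})\le b(A)/2\}.$$
These sets are disjoint and order-convex, and $b(A_i)\le b(A)/2$. At most one member of $A$ belongs to neither set. We call it the cube removed at $A$.

Our tree has root $T$, and the children of a vertex $A$ are the nonempty sets among $A_1,A_2$. Put $I_{A_i}=\widehat{e(A)}$. Choose $y_A\in Y$ in the cube removed at $A$, if there is one, and otherwise in any member of $A$.

The claim above gives (P2). At depth $t$ we have $b(A)\le2^{-t}b(T)$, so (3.2) gives (P3). Since all $b_I$ are positive, every cube is eventually removed. This gives (P4).

**Step 2: allotting volume.** Put $U(\emptyset)=0$ and
$$U(A)=4b(A)+\sum_{I\in A}\min\big(b_I,\ \tau_I\,b(A)^\theta\big).$$
Then $4b(A)\le U(A)\le5b(A)$, and therefore $U(A_i)\le\frac58U(A)$.

No term increases when we pass from $A$ to $A_1$ and $A_2$. By (3.2), the minimum indexed by $e=e(A)$ equals $\tau_eb(A)^\theta$. It either disappears or is multiplied by at most $2^{-\theta}<3/4$. Hence
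$$U(A_1)+U(A_2)\le U(A)-\tfrac14\tau_eb(A)^\theta\le(1-\eta)U(A),$$
where
$$\eta=\frac{\tau_e}{20\,b(A)^{1/n}}\le\frac1{20}.$$
The two numbers $U(A_i)/((1-\eta)U(A))$ have sum at most $1$. Each is at most $\frac58\cdot\frac{20}{19}<\frac23$. We can therefore choose $t_1,t_2\in[\frac13,\frac23]$ such that
$$t_1+t_2=1,\qquad U(A_i)\le(1-\eta)\,t_i\,U(A).\tag{3.3}$$

**Step 3: the boxes.** We construct $R_A$ with volume $U(A)$ and with all ratios of side lengths at most $3$. Start with a cube at the root.

Given $R_A$, let $L$ be its longest side length, so that $L\ge b(A)^{1/n}$. Cut a longest side in the ratio $t_1:t_2$. Both resulting boxes have all side lengths in $[L/3,L]$. If $A_i\ne\emptyset$, shrink the $i$-th box homothetically about its centre to volume $U(A_i)$, and call the result $R_{A_i}$.

By (3.3), the ratio of the homothety is at most $(1-\eta)^{1/n}\le1-\eta/n$. On every side this leaves a margin of at least
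$$\frac{\eta L}{6n}\ge\frac{\tau_e}{120n}=\frac{2^{-m-1}}{120n}\,a_{I_{A_i}}.$$
This proves (P1).

**Step 4: the map, for all $n\ge1$.** By (P1), the collars $\Omega_A=R_A^+\setminus R_A$ are pairwise disjoint.

Let $\varphi_A$ be a product of $n$ one-variable cutoffs, equal to $1$ on $R_A$ and positive exactly on $R_A^+$. For the transitions, use rescaled copies of one smooth step whose derivative is nonzero throughout its open transition interval. Then $\nabla\varphi_A\ne0$ on $\Omega_A$, and all derivatives of positive order vanish outside $\Omega_A$. Define
$$g_A=(y_A-y_{A^-})\varphi_A,\qquad f=y_{\rm root}+\sum_{A\ne{\rm root}}g_A .$$
By (P2),
$$\|D^ig_A\|_\infty\lesssim\ell(I_A)^{1-i/s}\,\lambda_{j(I_A)}^{-i}\qquad(0\le i\le k+1).\tag{3.4}$$
At any point, at most one term of each depth is nonzero. By (P3), the series converges in $C^k$.

Suppose $s$ is an integer. The functions $D^sg_A$ vanish outside disjoint collars, and their norms tend to $0$ with the depth. Thus the series converges in $C^s$.

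Suppose $s$ is not an integer. Interpolating (3.4) between $i=k$ and $i=k+1$ bounds the $\alpha$-Hölder constants of the $D^kg_A$ uniformly. At most two terms contribute to any difference $D^kf(x)-D^kf(x')$. So again $f\in C^s$.

It remains to identify the critical values. On $\Omega_A$ we have $f=y_{A^-}+g_A$. A point of $\Omega_A$ is therefore critical only if $y_A=y_{A^-}$, and then its value lies in $Y$. At a point belonging to no collar, $Df=0$ and the series telescopes. The value there is some $y_A$ or a limit of such points, so it lies in $Y$. Hence $\mathrm{CV}_0(f)\subset Y$.

Finally, the points of $\partial R_A$ lie in no collar and have value $y_A$. Since $\mathrm{CV}_0(f)$ is compact, (P4) gives $\mathrm{CV}_0(f)=Y$. ∎

## 4. Critical values have finite variation

We include a parameter $u\in\mathbb R^q$ in order to treat all ranks. Theorem A needs only $q=0$, in which case $u$ is absent and $\mathbb R^0$ has measure $1$.

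**Proposition 6.** *Let $p\ge1$ and $0\le q<m$. Let $g\in C^{k,\alpha}(\mathbb R^q\times\mathbb R^p,\mathbb R^{m-q})$ have compact support, and put $F(u,x)=(u,g(u,x))$. If $K$ is a nonempty compact set on which $D_xg=0$, then*
$$V_{p,d}(F(K))<\infty,\qquad d=q+p/s .$$

*Proof.* Implied constants may depend on $g$, $K$, $s$ and the dimensions. Put
$$Y=F(K),\qquad\theta=1-1/p,\qquad r_j=2^{-j/s},\qquad a_j=2^{-jd/p}=r_j2^{-jq/p}.$$
For $z=(u,x)$ and $z'=(u',x')$, use the metric
$$\Delta(z,z')=|u-u'|^{1/s}+|x-x'|,$$
with Euclidean norms. A $\Delta$-ball of radius $r$ has volume proportional to $r^{sd}$. Note that $r_j^{sd}=a_j^p$.

**Step 1: the scale of flatness.** For $0\le i\le k$, the derivative $D_x^ig$ is bounded and Hölder of order $\min(1,s-i)\ge(s-i)/s$. Hence
$$|D_x^ig(u,x)-D_x^ig(u',x)|\lesssim|u-u'|^{(s-i)/s}.\tag{4.1}$$
Define
$$\rho_0(z)=\max_{1\le i\le k}|D_x^ig(z)|^{1/(s-i)}.$$
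Write $\Delta=\Delta(z,z')$. Taylor's formula in $x$, together with (4.1), gives
$$|D_x^ig(z')-D_x^ig(z)|\lesssim\sum_{b=i+1}^k\rho_0(z)^{s-b}\Delta^{b-i}+\Delta^{s-i}\qquad(0\le i\le k).\tag{4.2}$$
In particular, $\rho_0(z')\lesssim\rho_0(z)+\Delta$. Now put
$$\rho(z)=\min_{z'\in K}\big(\rho_0(z')+\Delta(z,z')\big).$$
This function is $1$-Lipschitz for $\Delta$ and has bounded sublevel sets. We have $\rho_0\lesssim\rho$ everywhere, and $\rho\le\rho_0$ on $K$. Consequently
$$|D_xF|\lesssim\rho^{s-1},\qquad |F(z')-F(z)|\lesssim(\rho(z)+\Delta)^{s-1}\Delta .\tag{4.3}$$

Call a cube $I\in T(Y)$ of generation $j$ *flat* if it contains $F(z)$ for some $z\in K$ with $\rho(z)\le r_j/2$. We estimate the contributions of flat and non-flat cubes separately.

**Step 2: flat cubes.** For $\Lambda\ge1$, let $\Lambda I$ denote the closed concentric dilate of $I$. For $I\in T(Y)$ of generation $j$, put
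$$E_I=\{z:F(z)\in3I,\ \rho(z)\le r_j\}.$$
Let $X_I$ be the projection of $E_I$ to $\mathbb R^p$, and let $P_I$ be the projection of $3I$ to the first $q$ coordinates. Then $E_I\subset P_I\times X_I$.

Every point of $P_I\times X_I$ is within $\Delta$-distance $O(r_j)$ of $E_I$. By (4.3), there is a constant $\Lambda\ge3$, independent of $I$, such that
$$F\in\Lambda I\quad\text{and}\quad\rho\le\Lambda r_j\qquad\text{on }P_I\times X_I.\tag{4.4}$$
Define
$$G_I=\{z:F(z)\in2\Lambda I,\ \rho(z)\le2\Lambda r_j\},\qquad w_I=\int_{G_I}(\rho/r_j)^{s-1}\,dz .$$
In each generation the sets $G_I$ have bounded overlap. Since $s>1$, summing a geometric series gives
$$\sum_I\mathbf 1_{G_I}(z)\,\big(\rho(z)/r_{j(I)}\big)^{s-1}\lesssim1\qquad\text{for every }z.\tag{4.5}$$
All the $G_I$ lie in one bounded set, so $\sum_Iw_I<\infty$.

We next show that
$$W(I)\lesssim w_I+|E_I|.\tag{4.6}$$
Fix $N$ with $2\Lambda2^{-N/s}\le1$. There are boundedly many cubes $J\subset I$ with $j(J)<j+N$. Each has $G_J\subset G_I$, and hence $w_J\lesssim w_I$. All other cubes $J\subset I$ have $G_J\subset E_I$. By (4.5), their total weight is $O(|E_I|)$. This proves (4.6).

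Now suppose that $I$ is flat. By (4.3), $E_I$ contains a $\Delta$-ball of radius comparable to $r_j$. Thus
$$|E_I|\gtrsim a_j^p.\tag{4.7}$$
Choose a smooth cutoff $\psi$ that equals $1$ on $\Lambda I$, vanishes outside $2\Lambda I$, and has gradient $O(2^j)$. Choose a smooth cutoff $\chi$ that equals $1$ on $[0,\Lambda r_j]$, vanishes on $[2\Lambda r_j,\infty)$, and has derivative $O(1/r_j)$. Put
$$v=(\psi\circ F)(\chi\circ\rho).$$
Each $v(u,\cdot)$ is Lipschitz with compact support. By (4.3) and $2^j=r_j^{-s}$, we have almost everywhere
$$|\nabla_xv|\lesssim\big(2^j\rho^{s-1}+r_j^{-1}\mathbf 1_{\{\rho\ge\Lambda r_j\}}\big)\mathbf 1_{G_I}\lesssim r_j^{-1}(\rho/r_j)^{s-1}\mathbf 1_{G_I}.$$

For $u\in P_I$, (4.4) shows that $v(u,\cdot)=1$ on $X_I$. The Sobolev inequality $\|\phi\|_{p/(p-1)}\lesssim\|\nabla\phi\|_1$, with the supremum norm on the left when $p=1$, gives
$$|X_I|^\theta\lesssim\int|\nabla_xv(u,x)|\,dx .$$
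Integrate over $u\in P_I$. Since $a_j\le r_j|P_I|^{1/p}$, we obtain
$$a_j|E_I|^\theta\le r_j|P_I|\,|X_I|^\theta\lesssim w_I.\tag{4.8}$$

By (4.7) and (4.8), $w_I\gtrsim a_j^p>0$. Hence $a_jw_I^\theta\lesssim w_I$. Combining this with (4.6) and (4.8) gives $a_jW(I)^\theta\lesssim w_I$ for every flat cube. Lemma 2(a) now yields
$$\sup_\nu\sum_{I\text{ flat}}a_{j(I)}\nu(I)^\theta<\infty.\tag{4.9}$$

If $k=1$, then $\rho=0$ on $K$. Every cube is flat, and the proof is complete. Assume from now on that $k\ge2$.

**Step 3: a gain below the scale of flatness.** We claim that there is $c_0\in(0,\frac12]$ with the following property. Let $z_0\in K$ have $R=\rho(z_0)>0$, and put $Z=\{z\in K:\Delta(z,z_0)\le c_0R\}$. Then
$$N_j(F(Z))\lesssim(R/r_j)^{sd-1/k}\qquad\text{whenever }r_j\le3R.\tag{4.10}$$

We use the standard sublevel estimate. If $b\ge1$ and a real $C^b$ function $\phi$ on an interval satisfies $|\phi^{(b)}|\ge A>0$, then
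$$|\{|\phi|\le\varepsilon\}|\le C_b(\varepsilon/A)^{1/b}.\tag{4.11}$$
Indeed, a sublevel set of measure at least $L$ contains $b+1$ points with mutual distances at least $L/(2b)$. The divided difference at these points is $O(\varepsilon L^{-b})$. By Rolle's theorem it equals $\phi^{(b)}(\xi)/b!$ for some $\xi$, which gives (4.11).

We have $R\le\rho_0(z_0)\lesssim R$ and $D_xg(z_0)=0$. Hence there are $i\in\{2,\dots,k\}$, a component $\gamma$ of $g$, and a unit vector $e\in\mathbb R^p$ such that
$$|\partial_e^i\gamma(z_0)|\gtrsim R^{s-i}.$$
By (4.2), this derivative varies by $O(c_0^\alpha R^{s-i})$ on the ball $\mathcal B=\{z:\Delta(z,z_0)\le2c_0R\}$. Fix $c_0$, independently of $z_0$, so small that $|\partial_e^i\gamma|\gtrsim R^{s-i}$ throughout $\mathcal B$.

Let $t=c_0r_j/3\le c_0R$. The $t$-neighbourhood of $Z$ for the metric $\Delta$ lies in $\mathcal B$. Since $D_xg=0$ on $Z$ and $s>2$, (4.2) gives $|\partial_e\gamma|\lesssim R^{s-2}t$ on this neighbourhood.

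Apply (4.11), with $b=i-1$, to $\partial_e\gamma$ on each segment of $\mathcal B$ in direction $(0,e)$. The neighbourhood meets each such segment in a set of length
$$\lesssim(R^{i-2}t)^{1/(i-1)}\le R\,(t/R)^{1/k}.$$
By Fubini's theorem, its volume is $O(R^{sd}(t/R)^{1/k})$. A maximal $t$-separated subset of $Z$ therefore has $O((R/t)^{sd-1/k})$ points. The $\Delta$-balls of radius $t$ about these points cover $Z$.

Consider one such ball, with centre $(u_1,x_1)$. Let $P$ be the Taylor polynomial of degree $k$ of $g(u_1,\cdot)$ at $x_1$. For $(u,x)\in K$ in this ball, (4.1) and Taylor's formula give
$$|u-u_1|\le t^s,\qquad|g(u,x)-P(x)|\lesssim t^s,\qquad|DP(x)|\lesssim t^{s-1}.$$
Apply Yomdin's lemma to each component of $P$. It shows that the corresponding values $F(u,x)$ lie in $O(1)$ cubes of side $t^s\le2^{-j}$. This proves (4.10).

**Step 4: non-flat cubes.** Apply the $5r$-covering lemma to the $\Delta$-balls of radius $c_0\rho(z)/5$ centred at points $z\in K\cap\{\rho>0\}$. We obtain countably many disjoint balls, with centres $z_i$, such that the corresponding sets $Z_i$ of Step 3 cover $K\cap\{\rho>0\}$. Put $R_i=\rho(z_i)$. The disjoint balls lie in a bounded set, so
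$$\sum_iR_i^{sd}<\infty .$$

Let $Y_i=F(Z_i)\setminus\bigcup_{i'<i}F(Z_{i'})$. These are disjoint Borel sets.

Let $I$ be a non-flat cube of generation $j$. Every $z\in K$ with $F(z)\in I$ has $\rho(z)>r_j/2$, so the sets $Y_i$ cover $Y\cap I$. If $I$ meets $Y_i$, then $r_j\le3R_i$, because $\rho\le\frac32R_i$ on $Z_i$.

Subadditivity, Hölder's inequality and (4.10) now give, for every probability measure $\nu$ on $Y$,
$$\begin{aligned}
\sum_{I\text{ non-flat}}a_{j(I)}\nu(I)^\theta
&\le\sum_i\ \sum_{j:\,r_j\le3R_i}a_j\,N_j(F(Z_i))^{1/p}\,\nu(Y_i)^\theta\\
&\lesssim\sum_iR_i^{sd/p}\,\nu(Y_i)^\theta\sum_{j:\,r_j\le3R_i}(r_j/R_i)^{1/(kp)}\\
&\lesssim\Big(\sum_iR_i^{sd}\Big)^{1/p}.
\end{aligned}$$
Together with (4.9), this proves the proposition. ∎

## 5. Proofs of the theorems

### Proof of Theorem A

The implication $1\Rightarrow2$ is trivial, and $3\Leftrightarrow4$ is Lemma 4.

For $2\Rightarrow3$, write $\{Df=0\}$ as a finite union of compact sets, each contained in a chart. In each chart, multiply $f$ by a cutoff equal to $1$ near that compact set, and apply Proposition 6 with $q=0$ and $p=n$. Monotonicity and finite subadditivity give $V_{n,n/s}(Y)<\infty$.

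For $3\Rightarrow1$, transfer the map of Proposition 5 to a chart diffeomorphic to $\mathbb R^n$. Extend it to $M$ by its constant value near infinity, which belongs to $Y$. ∎

### Proof of Theorem B

Put $p=n-q$. Since $h$ is monotone, $\mathcal J(h)$ converges if and only if the series
$$\sum_j\big(2^{-jd}/h(2^{-j})\big)^{1/p}\tag{5.1}$$
converges.

(a) We first show that $\mathrm{CV}_q(f)$ is a countable union of compact sets with finite $V_{p,d}$.

Consider a point where $Df$ has rank $q'\le q$. Permute the target coordinates and apply the inverse function theorem in $C^{k,\alpha}$. In suitable local coordinates on the domain, $f$ takes the form $(u,x)\mapsto(u,g(u,x))$ with $u\in\mathbb R^{q'}$. The rank equals $q'$ exactly where $D_xg=0$.

After cutting off $g$, Proposition 6 applies. Thus the image of $\{\operatorname{rank}Df=q'\}$ is a countable union of compact sets $Y$ with
$$V_{n-q',d'}(Y)<\infty,\qquad d'=q'+(n-q')/s.$$
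For $q'=q$ this is the assertion. For $q'<q$ we have $d'<d$. The left inequality in (2.2) gives $N_j(Y)\lesssim2^{jd'}$, and the right inequality then gives $V_{p,d}(Y)<\infty$.

Suppose one of these sets has $\mathcal H^h(Y)>0$. By Frostman's lemma [4, Chapter II], it carries a probability measure with $\nu(I)\lesssim h(\ell(I))$ for all $I\in T(Y)$. Then
$$\sum_{j(I)=j}\nu(I)^{1-1/p}\gtrsim h(2^{-j})^{-1/p}.$$
Hence the series (5.1) is at most a constant times $V_{p,d}(Y)<\infty$. This contradicts $\mathcal J(h)=\infty$.

(b) Normalize $h(1)=1$. Put
$$h_0(t)=h(t)/t^q,\qquad e_j=\lfloor-\log_2h_0(2^{-j})\rfloor .$$
The hypotheses give $e_0=0$ and $0\le e_{j+1}-e_j\le m-q$.

Start with $[0,1]^{m-q}$. In each retained cube of generation $j$, retain $2^{e_{j+1}-e_j}$ closed dyadic children. The resulting compact set $Y$ satisfies $N_j(Y)\lesssim1/h_0(2^{-j})$. Dividing mass equally among retained children defines a probability measure $\nu$ on $Y$. It gives mass $O(h_0(t))$ to every ball of radius $t\in(0,1]$.

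By (2.2) and the convergence of (5.1), we have $V_{p,p/s}(Y)<\infty$. Proposition 5 gives $g\in C^s(\mathbb R^p,\mathbb R^{m-q})$ with $\mathrm{CV}_0(g)=Y$.

Put $f(u,x)=(u,g(x))$. Then $\mathrm{CV}_q(f)\supset[0,1]^q\times Y$. The product of Lebesgue measure and $\nu$ gives mass $O(h(t))$ to balls of radius $t$. By the mass distribution principle, $\mathcal H^h(\mathrm{CV}_q(f))>0$. ∎

### Proof of Theorem C

Put $\theta=1-1/n$. For $i\ge0$, let
$$\ell_i=2^{-is/n}(i+1)^{-s},\qquad\gamma_i=\ell_i-2\ell_{i+1}>0,\qquad L_i=2^i\ell_i .$$

Let $Y\subset[0,1]$ be the symmetric Cantor set whose $i$-th stage consists of $2^i$ intervals of length $\ell_i$. It is null because $L_i\to0$. For each $i$ it has $2^i$ gaps of length $\gamma_i$, and
$$\sum_i2^i\gamma_i^{n/s}\le\sum_i(i+1)^{-n}<\infty .$$

Let $\nu$ be the natural probability measure on $Y$. Choose $j_i$ with $\ell_i/2<2^{-j_i}\le\ell_i$. These integers are distinct. A dyadic interval of generation $j_i$ meets at most two intervals of stage $i$, so its mass is at most $2^{1-i}$. Therefore
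$$V_{n,n/s}(Y)\ge\sum_i2^{-j_i/s}\,2^{(i-1)/n}\gtrsim\sum_i\frac1{i+1}=\infty .$$

Now rearrange the gaps by stage. Put
$$P_i=\{L_{i+1}+t\gamma_i:t=1,\dots,2^i\},\qquad Y'=\{0\}\cup\bigcup_iP_i .$$
Since $L_i-L_{i+1}=2^i\gamma_i$, the set $Y'$ is compact and countable, and it has the same gap lengths as $Y$.

Fix a generation $j$. The point $0$ and all the sets $P_i$ with $2^jL_i<1$ lie in the single interval $[0,2^{-j})$. For the remaining $i$,
$$N_j(P_i)\le\min(2^i,\ 1+2^jL_i)\le2^{i+1}\min(1,2^j\ell_i).$$
Hence every probability measure $\nu$ on $Y'$ satisfies
$$\sum_{j(I)=j}\nu(I)^\theta\le1+\sum_i\big(2^{i+1}\min(1,2^j\ell_i)\big)^{1/n}\nu(P_i)^\theta .$$
Since $s>n$, we have $\sum_j2^{-j/s}\min(1,2^j\ell_i)^{1/n}\lesssim\ell_i^{1/s}$. Multiplying by $2^{-j/s}$ and summing over $j$ gives
$$V_{n,n/s}(Y')\lesssim1+\sup_\nu\sum_i\frac{\nu(P_i)^\theta}{i+1}\le1+\Big(\sum_i(i+1)^{-n}\Big)^{1/n}<\infty .$$
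Theorem A now gives the assertions about both $Y$ and $Y'$. ∎
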